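\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\PP{{\bf P}}
\def\OO{{\mathcal O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The Koszul property of general curves]{Gr\"obner bases of quadrics and the Koszul property of general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general curve of genus $g$ and $L$ a very general line bundle of degree $d$ on $C$. We prove that the section ring of $L$ is Koszul if and only if $d\geq g+1+2\sqrt g$. We also find the exact bound for curves of each gonality. The proof uses linear forms of square zero and reverse lexicographic orders. The same tools show that $e\geq 3$ general quadrics in $N\geq e$ variables define a G-quadratic algebra if and only if $N-e>\frac{3}{16}(e-2)^2$.
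\end{abstract}
\maketitle

\section{Introduction}

Throughout, $K$ is an algebraically closed field. A graded algebra $R=\oplus_{i\geq 0}R_i$ with $R_0=K$ is \emph{Koszul} if $\Tor_i^R(K,K)_j=0$ for $i\neq j$. Such an algebra is generated by $R_1$ and has quadratic relations. It is \emph{G-quadratic} if it is generated by $R_1$ and, for some basis of $R_1$ and some term order, its ideal of relations has a quadratic Gr\"obner basis. G-quadratic algebras are Koszul. For a line bundle $L$ on a projective curve $C$ we put $R(C,L)=\oplus_{i\geq 0}H^0(C,L^i)$. We call $L$ \emph{nonspecial} if $H^1(C,L)=0$. \emph{Very general} means outside a countable union of proper closed subsets of the parameter space.

It is known exactly when a generic space of quadrics defines a Koszul algebra (Fr\"oberg and L\"ofwall \cite{FL}), and when a generic set of points does (Conca, Trung and Valla \cite{CTV}). For curves only sufficient conditions were available. Butler \cite{Bu} proved that $R(C,L)$ is Koszul if $C$ is smooth of genus $g$ and $\deg L\geq 2g+2$; see also \cite{P,CRV}. Canonical curves are treated in \cite{VF,P,PaP}. The refinements involving the Clifford index, see \cite{Bu,PaP}, reach a general line bundle on a general curve only from degree about $3g/2$ on. Ballico \cite{Ba} obtained quadratic equations in much lower degree, but not the Koszul property.

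Our main result determines the exact range.

\begin{theorem}\label{main}
Let $K$ be uncountable, and let $g\geq 0$ and $d\geq 1$.
\begin{itemize}
\item[(1)] Let $C$ be a very general smooth curve of genus $g$ and $L$ a very general line bundle of degree $d$ on $C$. Then $R(C,L)$ is Koszul if and only if
$$d\geq g+1+2\sqrt g.$$
\item[(2)] Suppose $K$ has characteristic $0$ and $g,k\geq 2$. Let $C$ be very general among the smooth curves of genus $g$ with a $g^1_k$, and let $L$ be very general of degree $d$. If $(k-1)^2\leq g$, then $R(C,L)$ is Koszul if and only if
$$d\geq g+k+\frac{g}{k-1}.$$
If $(k-1)^2\geq g$, the bound is that of {\rm (1)}.
\end{itemize}
\end{theorem}

Thus a very general nonspecial, linearly normal curve of genus $g$ in $\PP^r$ is projectively normal and Koszul exactly when $4g\leq (r-1)^2$. For $k=2$, part (2) gives Butler's bound.

\begin{corollary}\label{hvec}
Let $K$ be uncountable and $n,g\geq 0$. There is a Koszul normal domain of dimension $2$ with $h$-polynomial $1+nz+gz^2$ if and only if $4g\leq n^2$.
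\end{corollary}

The proof uses initial ideals of the shape found in Conca's study \cite{C2} of Artinian algebras with $\dim R_2=3$. There, a linear form of square zero is made the smallest variable of a reverse lexicographic (revlex) order, and the initial ideal is shown to contain $(X)^2+(Y)^2$ for a partition $X\cup Y$ of the variables. In that setting one of the blocks has at most two elements. We allow both to be large, and produce them on a nodal curve which we then smooth. The size of a block controls the gonality of the smoothing.

Linear forms of square zero also answer a second question. Complete intersections of quadrics are always Koszul. Eisenbud, Reeves and Totaro \cite{ERT} proved that $e$ general quadrics in $N\geq e$ variables do not define a G-quadratic algebra if $N-e<(e-1)(e-2)/6$. The case $N=e=3$ is the exception found in \cite{C2}. Their bound is not sharp.

\begin{theorem}\label{ci}
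Suppose the characteristic of $K$ is not $2$, and let $3\leq e\leq N$. The algebra defined by $e$ general quadrics in $N$ variables is G-quadratic if and only if $N-e>\frac{3}{16}(e-2)^2$.
\end{theorem}

This completes the classification of the generic quadratic algebras that are G-quadratic.

\begin{corollary}\label{generic}
Suppose the characteristic of $K$ is not $2$, and let $1\leq e\leq\binom{N+1}2$. The algebra defined by $e$ general quadrics in $N$ variables is G-quadratic if and only if $e\leq 2$, or $e>\binom N2$, or $N-e>\frac3{16}(e-2)^2$.
\end{corollary}

Corollary \ref{hvec} follows from \ref{main}(1), formula \eqref{hilb} and the first paragraph of the proof of \ref{obs}. For \ref{generic}, the case $e\leq 2$ follows by simultaneous diagonalization, and the case $3\leq e\leq N$ is \ref{ci}. If $e>N$ the algebra is Artinian. Then a quadratic Gr\"obner basis contains the square of the smallest variable, and a general space of $e$ quadrics contains a nonzero square only if $e>\binom N2$. The converse for $e>\binom N2$ is proved in \cite{C1}.

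We refer to \cite{PP} for Koszul algebras and their quadratic duals.

\section{Proof of the main result}

Let $L$ be a nonspecial line bundle of degree $d\geq g+1$ on a smooth curve $C$ of genus $g$, and set $n=d-g-1$. All positive powers of $L$ are nonspecial, so by Riemann--Roch the Hilbert series of $R=R(C,L)$ is
\begin{equation}\label{hilb}
H_R(z)=\frac{1+nz+gz^2}{(1-z)^2}.
\end{equation}
The sufficiency of the bounds in \ref{main} will come from a single example in each degree.

\begin{proposition}\label{exist}
Let $a,b\geq 0$ and $0\leq g\leq ab$. Over some algebraically closed extension of $K$ there are a smooth connected curve $C$ of genus $g$, a map $C\to\PP^1$ of degree $a+1$, and a nonspecial line bundle $L$ of degree $g+a+b+1$ such that $R(C,L)$ is Koszul.
\end{proposition}

Put $n=a+b$ and $d=g+n+1$. Fix a subset $G\subseteq\{1,\dots,a\}\times\{1,\dots,b\}$ with $g$ elements. Fix also pairwise non-proportional nonzero linear forms $\alpha_1,\dots,\alpha_a,\beta_1,\dots,\beta_b$ in $K[u,v]$. Let $I$ be the ideal of $S=K[x_1,\dots,x_a,y_1,\dots,y_b,u,v]$ generated by
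\begin{equation}\label{eqs}
\begin{gathered}
x_i(x_i-\alpha_i),\quad x_ix_{i'}\ \ (i\neq i'),\qquad y_j(y_j-\beta_j),\quad y_jy_{j'}\ \ (j\neq j'),\\
x_iy_j\quad ((i,j)\notin G).
\end{gathered}
\end{equation}
Modulo $u,v$, the $x_i$ span a space of square zero, and so do the $y_j$. This way of lifting a monomial ideal goes back to Hartshorne \cite{H}, see also \cite{MN}. It was applied to the Koszul property of points in \cite{CTV}.

\begin{lemma}\label{model}
Let $C_0\subset\PP^{n+1}$ be the scheme defined by $I$.
\begin{itemize}
\item[(1)] $S/I$ is G-quadratic and equals $R(C_0,\OO(1))$.
\item[(2)] $C_0$ is a connected nodal union of $d$ lines, it has arithmetic genus $g$, and $H^1(C_0,\OO(i))=0$ for $i\geq 1$.
\item[(3)] There is a map $f\colon C_0\to\PP^1$ which sends $a+1$ of the lines isomorphically onto $\PP^1$ and contracts the others. The union $E$ of the contracted lines has $H^1(\OO_E)=0$.
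\end{itemize}
\end{lemma}

\begin{proof}
Take a revlex order in which $u,v$ are the smallest variables. The leading terms of \eqref{eqs} generate
$$J=(x_1,\dots,x_a)^2+(y_1,\dots,y_b)^2+(x_iy_j:(i,j)\notin G).$$
So $S/I$ is generated as a $K[u,v]$-module by the $d$ monomials $1$, $x_i$, $y_j$, and $x_iy_j$ with $(i,j)\in G$.

Let $\widehat G$ consist of $G$, the pairs $(i,0)$ with $0\leq i\leq a$, and the pairs $(0,j)$ with $1\leq j\leq b$. It has $d$ elements. For $(i,j)\in\widehat G$ let $\ell_{ij}$ be the line on which $x_i=\alpha_i$ (if $i>0$), $y_j=\beta_j$ (if $j>0$), and all other $x$'s and $y$'s vanish. These are $d$ distinct lines in $C_0$, each with homogeneous coordinates $u,v$. The coordinate ring of their union is a quotient of $S/I$ of rank $d$ over $K[u,v]$. Hence the $d$ monomials are a basis of $S/I$ over $K[u,v]$, and $S/I$ is that coordinate ring. It follows that $J$ is the initial ideal of $I$.

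The ring $S/I$ is Cohen--Macaulay of dimension $2$, so it equals $R(C_0,\OO(1))$. The projection $(u:v)$ pushes $\OO_{C_0}$ forward to $\OO\oplus\OO(-1)^n\oplus\OO(-2)^g$ on $\PP^1$. This gives the connectedness, the genus and the vanishing in (2).

Suppose that $\ell_{ij}$ and $\ell_{i'j'}$ meet and $i\neq i'$. At the common point $\alpha_i$ vanishes if $i>0$, and $\alpha_{i'}$ vanishes if $i'>0$. The same holds for the $\beta$'s if $j\neq j'$. But at most one of the $\alpha$'s and $\beta$'s vanishes at any point of $\PP^1$. So the only intersections are
$$\ell_{0j}\cap\ell_{ij}\ \text{ over }\alpha_i=0\ \ (i>0),\qquad \ell_{i0}\cap\ell_{ij}\ \text{ over }\beta_j=0\ \ (j>0).$$
No point lies on three lines, and therefore $C_0$ is nodal.

For $j>0$ let $E_j=\bigcup_i\ell_{ij}$. The $E_j$ are disjoint trees of lines, and $E_j$ meets $\bigcup_i\ell_{i0}$ only over $\beta_j=0$. Define $f$ to be $(u:v)$ on each $\ell_{i0}$, and to send $E_j$ to the zero of $\beta_j$. These definitions agree at the nodes, which proves (3).
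\end{proof}

The next two lemmas are applications of standard techniques.

\begin{lemma}\label{smooth}
There is a flat projective family over $K[[t]]$, with special fibre $C_0$ and smooth generic fibre, to which both $\OO(1)$ and $f$ extend.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the sheaf of derivations of $\OO_{C_0}$, and let $\mathcal N$ be the cokernel of $df\colon\mathcal T\to f^*T_{\PP^1}$. A derivation of a nodal curve preserves the ideal of each component. So the image of $df$ vanishes on $E$, and $\mathcal N$ surjects onto $f^*T_{\PP^1}|_E\cong\OO_E$. The kernel has finite length, because $df$ is generically onto along the other components. Thus $H^1(\mathcal N)=0$. Since $H^2$ vanishes on a curve, the map
\begin{equation}\label{onto}
H^1(\mathcal T)\longrightarrow H^1(f^*T_{\PP^1})
\end{equation}
is surjective.

Suppose $(C_0,f)$ has been extended over $K[t]/(t^m)$, with local equation $\xi\eta=t$ at every node. The deformations of a nodal curve map smoothly to the product of the deformations of its nodes \cite[1.5]{DM}. So the curve extends over $K[t]/(t^{m+1})$ with the same local equations. The obstruction to extending $f$ lies in $H^1(f^*T_{\PP^1})$. Regluing the extended curve by a class in $H^1(\mathcal T)$ preserves the local equations, and changes the obstruction by the image of that class under \eqref{onto}. We may therefore choose the extension so that $f$ extends.

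The line bundle $\OO(1)$ extends at each step because $H^2(\OO_{C_0})=0$. It is ample, so Grothendieck's existence theorem algebraizes the formal family together with the line bundle and the map. The local equations show that the generic fibre is smooth.
\end{proof}

\begin{lemma}\label{semi}
Let $\pi\colon\mathcal C\to B$ be a flat projective family of geometrically connected nodal curves over a Noetherian scheme. Let $\mathcal L$ be a line bundle whose positive powers are nonspecial on every fibre. The set of $s\in B$ for which $R(\mathcal C_s,\mathcal L_s)$ is Koszul is an intersection of countably many open sets.
\end{lemma}

\begin{proof}
The sheaves $\pi_*\mathcal L^i$ are locally free and commute with base change. The degree $j$ part of the normalized bar complex of $\oplus_i\pi_*\mathcal L^i$ is thus a finite complex of vector bundles on $B$. Its homology at $s$ is the degree $j$ part of the $\Tor$ of the residue field over $R(\mathcal C_s,\mathcal L_s)$. Hence the vanishing of each $\Tor_i$ in each degree $j$ is an open condition.
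\end{proof}

\begin{proof}[Proof of \ref{exist}]
Apply \ref{semi} to the family of \ref{smooth}. The closed fibre is Koszul by \ref{model}, and every open set containing the closed point contains the generic point. So the geometric generic fibre has a Koszul section ring. It is smooth and connected of genus $g$. It carries a nonspecial line bundle of degree $d$ and a map of degree $a+1$ to $\PP^1$.
\end{proof}

The bounds are necessary for every curve and every nonspecial line bundle. Part (1) below is the usual numerical obstruction, used for points in \cite{CTV}.

\begin{lemma}\label{obs}
Let $L$ be nonspecial of degree $d\geq g+1$ on a smooth curve $C$ of genus $g\geq 1$, and put $n=d-g-1$. Suppose that $R=R(C,L)$ is Koszul.
\begin{itemize}
\item[(1)] We have $4g\leq n^2$.
\item[(2)] If $C$ has a $g^1_k$ and $k-1\leq n/2$, then $g\leq (k-1)(n-k+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
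By \eqref{hilb}, the quadratic dual $R^!$ has Hilbert series
$$1/H_R(-z)=(1+z)^2/(1-nz+gz^2).$$
The coefficients are nonnegative, so by Pringsheim's theorem the radius of convergence is a pole. Hence $z^2-nz+g$ has real roots, which is (1). If $\lambda\geq n/2$ is the larger root, then the radius is $1/\lambda$ and $g=\lambda(n-\lambda)$.

For (2), let $A$ be a line bundle of degree $k$ with two independent sections. By Riemann--Roch, $m=h^0(L\otimes A^{-1})\geq n+2-k$. In particular $m\geq 2$. Multiplication of sections gives a $1$-generic $2\times m$ matrix with entries in $R_1$, whose $2$-minors vanish in $R$. Let $T$ be the quotient of the symmetric algebra of $R_1$ by these minors. It is the coordinate ring of a rational normal scroll, so it is Cohen--Macaulay with $h$-polynomial $1+(m-1)z$ \cite[Ch.~6]{E}. An Artinian reduction of $T$ is $K[X]/(X)^2$ with $|X|=m-1$, and hence $T$ is Koszul.

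The surjection $T\to R$ is bijective in degree $1$, so it induces a surjection $R^!\to T^!$. The Hilbert series of $T^!$ is $(1+z)^{\dim T}/(1-(m-1)z)$. Comparing radii of convergence gives $\lambda\geq m-1\geq n-k+1\geq n/2$. The function $z(n-z)$ decreases for $z\geq n/2$, and (2) follows.
\end{proof}

\begin{proof}[Proof of \ref{main}]
If $d\leq g$, a general $L$ has $h^0(L)\leq 1$. Then $R(C,L)$ is not generated in degree $1$, and the inequalities of the theorem fail as well. So assume $n=d-g-1\geq 0$. A general $L$ is then nonspecial.

The moduli stack of smooth curves of genus $g$ is irreducible \cite{DM}. In characteristic $0$ so is the locus of curves with a $g^1_k$ \cite[Ch.~XXI]{ACG}. The stack of pairs $(C,L)$ with $\deg L=d$ is smooth with irreducible fibres over the stack of curves. So in both parts of the theorem the pairs with $L$ nonspecial form an irreducible family. By \ref{semi}, the very general member is Koszul as soon as one member, defined over any extension of $K$, is Koszul.

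(1) The inequality says that $4g\leq n^2$. It is necessary by \ref{obs}(1). If it holds, apply \ref{exist} with $a=\lfloor n/2\rfloor$ and $b=n-a$.

(2) Suppose $(k-1)^2\leq g$. The inequality says that $g\leq(k-1)(n-k+1)$. If it holds, apply \ref{exist} with $a=k-1$ and $b=n-a$. Conversely, if $R(C,L)$ is Koszul then $n\geq 2\sqrt g\geq 2(k-1)$ by \ref{obs}(1), so \ref{obs}(2) applies.

Suppose $(k-1)^2\geq g$. The condition $4g\leq n^2$ is again necessary. If it holds, take $a=\min\{k-1,\lfloor n/2\rfloor\}$ and $b=n-a$. Then $ab\geq g$, and the curve given by \ref{exist} has a $g^1_k$ because $a+1\leq k$.
\end{proof}

The following examples show the two extreme shapes of the blocks.

\begin{example}
Take $a=1$. Modulo $u,v$, the form $x_1$ has square zero and its multiples fill the degree $2$ component. This is the first case of the main lemma of \cite{C2}. The condition $g\leq b$ reads $d\geq 2g+2$, so one such form recovers Butler's range and no more.
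\end{example}

\begin{example}
Take $a=b=10$ and $|G|=100$. Then $C_0$ consists of $121$ lines in $\PP^{21}$. A very general pair of genus $100$ is Koszul exactly when $d\geq 121$, whereas Butler's bound is $202$. The bound $121$ is already valid for very general curves with a $g^1_{11}$. For very general trigonal curves of genus $100$ the exact bound is $153$.
\end{example}

\section{Complete intersections of quadrics}

In this section we prove \ref{ci}. The characteristic is not $2$, $S=K[x_1,\dots,x_N]$, $3\leq e\leq N$ and $\nu=N-e$. Call a sequence of quadrics $q_1,\dots,q_e$ \emph{triangular} if
$$q_k\in Kx_k^2+(x_{k+1},\dots,x_N)\qquad (1\leq k\leq e).$$
When all coefficients of the $x_k^2$ are nonzero, this says that each of $x_e,\dots,x_1$ has square zero modulo the later variables. Let $\mathcal L\subset (S_2)^e$ be the vector space of triangular sequences. Changes of basis and of coordinates give a map
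$$\Phi\colon \GL_e\times\GL_N\times\mathcal L\longrightarrow (S_2)^e.$$

\begin{lemma}\label{tri}
If $\Phi$ is dominant, $e$ general quadrics define a G-quadratic algebra. Otherwise they do not.
\end{lemma}

\begin{proof}
A general triangular sequence has revlex leading terms $x_1^2,\dots,x_e^2$. These are pairwise coprime, so the sequence is a Gr\"obner basis. This proves the first claim.

Conversely, suppose a complete intersection of $e$ quadrics has a quadratic Gr\"obner basis for a term order with $x_1>\dots>x_N$. The $e$ leading monomials generate an ideal of height $e$, so they are pairwise coprime. Their largest variables are therefore distinct, and we can number the basis so that the leading monomial of $q_k$ is at most $x_k^2$. Every other quadratic monomial in $x_1,\dots,x_k$ exceeds $x_k^2$. So the basis is triangular.
\end{proof}

Put
\begin{equation}\label{phi}
\varphi_e(m)=\frac{(e-m)(m-3)}2+\frac{(m-1)(m-2)}6
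=\frac{3(e-2)^2}{16}+\frac{1-(m-m_0)^2}3,
\end{equation}
where $m_0=(3e+6)/4$.

Suppose $\Phi$ is dominant, and let $1\leq m\leq e$. Let $\mathcal L_m\supseteq\mathcal L$ be defined by the triangularity condition for $k\leq m$, and by $q_k\in(x_{m+1},\dots,x_N)$ for $k>m$. Its codimension in $(S_2)^e$ is
$$\sum_{k\leq m}\left(\binom{k+1}2-1\right)+(e-m)\binom{m+1}2.$$
It is stable under the subgroup of $\GL_e\times\GL_N$ preserving the spaces $\langle q_{k+1},\dots,q_e\rangle$ and $\langle x_{k+1},\dots,x_N\rangle$ for $k\leq m$. That subgroup has codimension $\sum_{k\leq m}(N+e-2k)$. By dominance the second codimension is at least the first, which simplifies to $\nu\geq\varphi_e(m)$. The case $m=e$ is the bound of \cite{ERT}. We take instead $m=\lfloor m_0\rfloor$, which is at most $e$ because $e\geq 3$. Then \eqref{phi} gives $\nu>\frac3{16}(e-2)^2$.

From now on assume $\nu>\frac3{16}(e-2)^2$. For every integer $m$, the integer $6(\varphi_e(m)-\nu)$ is less than $2$ by \eqref{phi}. It is congruent to $m^2+2$ modulo $3$, so it is not $1$. Hence
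\begin{equation}\label{ineq}
\nu\geq\varphi_e(m)\ \text{ for all } m\in{\bf Z},\qquad \nu\geq\varphi_e(5)=e-3,\qquad 2\nu\geq e-2,
\end{equation}
where the last inequality also uses $\nu\geq 1$.

We show that the differential of $\Phi$ is surjective at some point. As in the proof of Debarre and Manivel \cite{DeM} for linear spaces on complete intersections, we count the covectors that annihilate its image. Consider the triangular sequences
$$q_k=x_k^2+2\sum_{j\leq k<a}\alpha_{kaj}\,x_ax_j,$$
and let $Q_k$ be the symmetric matrix of $q_k$. Write $\alpha^{(a)}$ for the collection of parameters with middle index $a$. Identify $K^k$ with the span of the first $k$ coordinate vectors of $K^N$. For every $\alpha$, the quadrics $q_1,\dots,q_k$ have no nonzero common zero in $K^k$.

Under the trace pairing, a covector annihilating the image of the differential at $(1,1,q)$ is a sequence of symmetric matrices $\Psi_1,\dots,\Psi_e$ such that
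\begin{itemize}
\item[(i)] $\Psi_k$ is supported in the upper left $k\times k$ block and has $(k,k)$ entry $0$;
\item[(ii)] $\tr(\Psi_kQ_l)=0$ for all $k,l$;
\item[(iii)] $\sum_kQ_k\Psi_k=0$.
\end{itemize}
Write $\Psi_k[j]$ for the $j$-th row of $\Psi_k$, and put $\Psi_a=0$ for $a>e$. Row $a$ of (iii) reads
\begin{equation}\label{row}
\Psi_a[a]+\sum_{j\leq k<a}\alpha_{kaj}\Psi_k[j]=0.
\end{equation}
Let $U_k\subseteq K^k$ be the span of the rows of $\Psi_1,\dots,\Psi_k$. As $\alpha^{(a)}$ varies, the sum in \eqref{row} takes all values in $U_{a-1}$.

For $k\leq e$, let $Z_k(r)$ be the variety of data $(\alpha^{(1)},\dots,\alpha^{(k)},\Psi_1,\dots,\Psi_k)$ that satisfy (i), (ii), \eqref{row} for $a\leq k$, and $\dim U_k=r$. These conditions do not involve the remaining parameters. Let $D_k(r)$ be $\dim Z_k(r)$ minus the number of parameters in $\alpha^{(1)},\dots,\alpha^{(k)}$. Thus $D_k(0)=0$. Put
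$$H_k(r)=r(k-3)\ \text{ for } 2\leq r\leq 5,\qquad H_k(r)=r\varphi_k(r)\ \text{ for } r\geq 5.$$

\begin{lemma}\label{count}
The variety $Z_k(1)$ is empty, $D_k(2)\leq k-2$, and $D_k(r)\leq H_k(r)$ for $3\leq r\leq k$.
\end{lemma}

\begin{proof}
Let $U\subseteq K^k$ have dimension $r$. The restrictions of $q_1,\dots,q_k$ to $U$ have no nonzero common zero, so they span a space of dimension at least $r$. Hence the symmetric matrices with rows in $U$ that satisfy (ii) form a space of dimension at most $\binom r2$. In particular $Z_k(1)$ is empty.

Put $\gamma(r)=r(r-3)/2$. Fix a point of $Z_{k-1}(s)$. We bound the dimension of the set of its extensions to $Z_k(r)$, minus the number of parameters in $\alpha^{(k)}$.

\medskip
\noindent Case 1: $\Psi_k[k]=0$. Then \eqref{row} imposes $s$ conditions on $\alpha^{(k)}$. The space $U_k$ lies between $U_{k-1}$ and $K^{k-1}$, so it depends on $(r-s)(k-1-r)$ parameters. Given $U_k$, the matrix $\Psi_k$ depends on at most $\binom r2$ parameters. The total is at most $(r-s)(k-r)+\gamma(r)$.

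\medskip
\noindent Case 2: $\Psi_k[k]\neq 0$. Then $s>0$ by \eqref{row}. Also $U_k\not\subseteq K^{k-1}$ by symmetry of $\Psi_k$, so $r>s$. The space $U_k$ depends on at most $(r-s)(k-r)$ parameters. Given $\alpha^{(k)}$ and $U_k$, equation \eqref{row} fixes $\Psi_k[k]$. So two choices of $\Psi_k$ differ by a solution of (ii) with rows in $U_k\cap K^{k-1}$. The total is at most $(r-s)(k-r)+\binom{r-1}2=(r-s)(k-r)+\gamma(r)+1$.

\medskip
It follows that $Z_k(2)$ is empty for $k\leq 2$, and that $Z_3(3)$ is empty. We now use induction on $k$.

Let $r=2$. If $s=2$ we get at most $(k-3)+\gamma(2)=k-4$. If $s=0$, then $\Psi_k=ww'^{\,t}+w'w^t$ with $w,w'\in K^{k-1}$, and (ii) says that $w^tQ_lw'=0$ for $l<k$. The corresponding closed subset of $\PP^{k-2}\times\PP^{k-2}$ misses the diagonal, so it has dimension at most $k-3$. Hence these matrices $\Psi_k$ depend on at most $k-2$ parameters.

Let $r\geq 3$, so that $k\geq 4$. Direct computation gives
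$$H_k(r)-H_{k-1}(r)=\max\{r,\gamma(r)\},\qquad
H_{k-1}(j)-H_{k-1}(j-1)=\begin{cases}k-4,&3\leq j\leq 5,\\ (j-2)(k-j)+1,&j\geq 6,\end{cases}$$
and $\varphi_k(r)-(k-3)=(r-5)(3k-2r-4)/6$. The last identity shows that $H_k(r)\geq r(k-3)$.

If $s=0$, our bound is $r(k-r)+\gamma(r)\leq r(k-3)\leq H_k(r)$. If $s=r$, it is $H_{k-1}(r)+\gamma(r)\leq H_k(r)$. For $2\leq s<r$ we must show that
$$D_{k-1}(s)+(r-s)(k-r)+\gamma(r)+1\leq H_k(r).$$
For $(s,r)=(2,3),(2,4),(3,4)$ the left side is at most $2k-5$, $3k-8$, $4k-13$ respectively, and this suffices since $k\geq 4$. For $r\geq 5$, each difference $H_{k-1}(j)-H_{k-1}(j-1)$ with $3\leq j\leq r$ is at least $k-r+1$. Therefore
$$H_k(r)\geq H_{k-1}(s)+(r-s)(k-r)+\gamma(r)+(r-s).$$
This suffices for $s\geq 3$. It also suffices for $s=2$, because then $r-s\geq 3$ and $D_{k-1}(2)\leq k-3\leq H_{k-1}(2)+1$.
\end{proof}

\begin{proof}[Proof of \ref{ci}]
It remains to show that $\Phi$ is dominant under the assumption \eqref{ineq}. By \ref{count} and \eqref{ineq}, we have $D_e(r)\leq\nu r$ for all $r>0$. If $\dim U_e=r$, then for each of the $\nu$ indices $a>e$ equation \eqref{row} imposes $r$ independent conditions on $\alpha^{(a)}$. So the pairs $(\alpha,\Psi)$ with $\Psi\neq0$ satisfying (i)--(iii) form a variety of dimension at most the number of parameters $\alpha$. Its nonempty fibres over the parameter space are stable under scaling, so they have positive dimension. Hence for general $\alpha$ the only solution is $\Psi=0$. The differential of $\Phi$ is then surjective, and \ref{tri} applies.
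\end{proof}

The table gives the least value of $N-e$ allowed by \cite{ERT} and the true least value. They first differ for $10$ quadrics in $22$ variables.

\bigskip
\centerline{
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|}
\hline
$e$ &3&4&5&6&7&8&9&10&11&20\\ \hline\hline
\cite{ERT} &1&1&2&4&5&7&10&12&15&57\\ \hline
Theorem \ref{ci} &1&1&2&4&5&7&10&13&16&61\\ \hline
\end{tabular}}

\section{Final remarks}

Theorem \ref{main} concerns very general line bundles. Its proof gives a Gr\"obner basis only for the nodal curve $C_0$. We leave three questions open.
\begin{itemize}
\item[(1)] In the range of \ref{main}, does the Koszul locus contain a nonempty open set?
\item[(2)] For which $g$ and $d$ is $R(C,L)$ G-quadratic for a general pair $(C,L)$?
\item[(3)] Which special line bundles on a general curve have a Koszul section ring?
\end{itemize}
In (3) the $h$-polynomial has degree at least $3$, so two blocks of square zero no longer suffice. One must also make the sections of $L$ extend to the smoothing, which was automatic here.

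\end{document}
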